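# Extracting from local sources: the tight low-degree threshold, and explicit extractors for polylogarithmic entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** For fixed $r\ge2$ and every locality $d\le n^{1/(100r)}$, we show that the min-entropy at which degree-$r$ polynomials over $\mathbb F_2$ extract from $d$-local sources is $\Theta((dn\log n)^{1/r})$. Previous upper bounds for extraction were exponential in $d$. We also construct explicit extractors for polylogarithmic min-entropy for every constant locality, and more generally for polynomial sources of every constant degree. Such extractors were known only up to degree two.

## 1. Introduction

Let $X=g(Y)$, where $g:\mathbb F_2^m\to\mathbb F_2^n$ and $Y$ is uniform. The source $X$ is *$d$-local* if each output of $g$ reads at most $d$ inputs. It has *degree $d$* if each output is a polynomial of degree at most $d$. Every $d$-local source has degree $d$.

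An *$\varepsilon$-extractor* for a class of sources maps each of them to within statistical distance $\varepsilon$ of uniform. A *random degree-$r$ polynomial* has independent uniform coefficients on all multilinear monomials of degree at most $r$. Logarithms are base 2.

### Previous results

**Low-degree extractors.** Alrabiah, Chattopadhyay, Goodman, Li and Ribeiro [ACGLR] proved that a random degree-$r$ polynomial extracts from $d$-local sources of min-entropy $O(2^dd^2r(2^dn\log n)^{1/r})$. They also proved that every degree-$r$ polynomial is constant on some $d$-local source of min-entropy
$$\Omega\big(r(dn\log n)^{1/r}\big),\tag{1}$$
provided $2\le r\le c\log n$ and $d\le n^{1/(r-1)-2^{-10r}}/\log n$.

Alrabiah, Goodman, Mosheiff and Ribeiro [AGMR] improved the upper bound to $O(r(2^dn+dn\log n)^{1/r})$; see also [GGHNY]. For fixed $r$, this matches (1) only for $d=O(\log\log n)$, and it is vacuous for $d\ge r\log n$. For dispersers, which need only be nonconstant, [ACGLR] also gives $O(d^3r(n\log n)^{1/r})$.

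**Explicit extractors.** The stated end goal of [ACGLR] is an explicit extractor for min-entropy below $\sqrt n$, where the methods of [DW, Vio, Li16] stop. Chandrasekaran, Goodman and Zuckerman [CGZ] recently reached polylogarithmic min-entropy for degree 2, and hence for locality 2. They also reached $n^{1/3+\alpha}$ for $\mathrm{AC}^0$ sources, which include sources of any constant locality. For degree 3 and above, the best bound I know of is $n-\widetilde\Omega(\sqrt{\log n})$ [CGG].

### New results

**Theorem 1 (tight threshold).** For every $r\ge2$ there are $C,c>0$ such that the following holds for all $d\le n^{1/(100r)}$. With probability $1-o(1)$, a random degree-$r$ polynomial is an $n^{-c}$-extractor for $d$-local sources of min-entropy at least
$$C(dn\log n)^{1/r}.$$

By (1), this is optimal up to the constant $C$. The next theorem covers all $d$ and $r$, with smaller error.

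**Theorem 2.** There are absolute constants $C,c>0$ such that the following holds whenever $n\ge2$ and $k\ge C(d+r)(n\log n)^{1/r}$. With probability at least $0.99$, a random degree-$r$ polynomial is a $2^{-ck/(d+r)}$-extractor for $d$-local sources of min-entropy at least $k$.

Theorem 1 cannot be extended to the whole range in which (1) holds. The following bound exceeds (1) when $d\gg\sqrt n\log n$.

**Proposition 3.** If $\sqrt n\le d\le n^{3/4}$, then every quadratic polynomial is constant on some $d$-local source of min-entropy $\Omega(dn^{1/4})$.

Our second main result is explicit.

**Theorem 4 (explicit extractor).** There is an absolute constant $C$ such that, for large $n$ and $(\log n)^{Cd^4}\le k\le n$, there is a $\mathrm{poly}(n)$-time $n^{-\Omega(1)}$-extractor for degree-$d$ sources of min-entropy at least $k$. It outputs $k^{\Omega(1/d^4)}$ bits.

**Corollary 5.** There is a polynomial-time $n^{-\Omega(1)}$-extractor for both of the following classes:

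- (a) $d$-local sources of min-entropy $d\cdot 2^{O((\log n)^{4/5}(\log\log n)^{1/5})}=d\cdot n^{o(1)}$, for every $d$;
- (b) sources of min-entropy $n^\alpha$ sampled by polynomial-size $\mathrm{AC}^0$ circuits, for every fixed $\alpha>0$.

Part (a) is optimal up to the factor $n^{o(1)}$, because the uniform distribution on any $2^d$ points is $d$-local.

Two limitations should be noted. The error in Theorem 1 is polynomially small, whereas [ACGLR, AGMR] obtain exponentially small error for constant $d$. Also, the extractor of Theorem 4 is not claimed to have low degree.

## 2. Restrictions and the proof of Theorem 2

A *$p$-random restriction* $\rho$ keeps each input alive independently with probability $p$ and fixes the others uniformly. Write $g_\rho$ and $X_\rho$ for the restricted map and source. Then $X$ is the average of the sources $X_\rho$. Let $\mathrm{cp}$ denote collision probability. The following use of hypercontractivity comes from [LV, Vio].

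**Lemma 6.** If $H_\infty(X)\ge k$, then $\mathbb E\,\mathrm{cp}(X_\rho)\le2^{-pk/2}$. Hence $H_\infty(X_\rho)\ge pk/8$ except with probability $2^{-pk/4}$.

*Proof.* Two independent completions of $\rho$ are $(1-p)$-correlated uniform strings. By hypercontractivity, both lie in a given set of measure $\mu$ with probability at most $\mu^{2/(2-p)}\le\mu^{1+p/2}$. Sum over the fibres of $g$. The second claim follows from Markov's inequality and $H_\infty\ge\frac12\log(1/\mathrm{cp})$. ∎

For a $d$-local map with $d\le n$, we may take $m=nd$ by deleting or adding unread inputs. Suppose output $i$ reads $d_i$ live inputs. Listing these inputs and the truth tables gives a prefix-free encoding of $g_\rho$ of length
$$\sum_i\big(1+d_i(1+\lceil\log m\rceil)+2^{d_i}\big).$$
Call this length the *size* of $g_\rho$. It depends only on the live set, and there are at most $2^s$ maps of size at most $s$. Since $\mathbb E\,2^{d_i}\le e^{pd}$,
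$$\mathbb E\,\mathrm{size}(g_\rho)=O(e^{pd}\,n\log n).\tag{2}$$

*Proof of Theorem 2.* We use [AGMR, Theorem 1]. It states that for a fixed source $X'$ of min-entropy at least $k'\ge2r$, a random degree-$r$ polynomial $f$ satisfies $|\mathbb E(-1)^{f(X')}|\le2^{-c'k'/r}$ except with probability $2^{-c'\binom{k'}{\le r}}$.

We may assume $d\le k\le n$. Put $p=r/(d+r)$. By Lemma 6, (2) and Markov's inequality, some live set gives both size $O(e^rn\log n)$ and expected collision probability at most $3\cdot2^{-pk/2}$.

Fix the inputs outside this set at random. Except with probability $3\cdot 2^{-pk/4}$, the resulting source has min-entropy at least $k'=\lfloor pk/8\rfloor$. Moreover,
$$\binom{k'}{\le r}\ge(k'/r)^r\ge(C/16)^r\,n\log n.$$
For large $C$, a union bound over all maps of size $O(e^rn\log n)$ and min-entropy at least $k'$ finishes the proof. ∎

## 3. Proof of Theorem 1

In this section $n$ is large and implicit constants depend on $r$. For a large constant $C_0$, put
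$$k=\lceil C_0(dn\log n)^{1/r}\rceil,\qquad\delta=k^{-0.01},\qquad\Delta=nd/k.$$
Then $d\le k^{0.01}$ and $n\log n\le k^r$. We prove the theorem for min-entropy $2k$.

At most $k$ inputs are read by more than $\Delta$ outputs, and every fixing of these inputs leaves min-entropy at least $k$. So we may assume that $H_\infty(X)\ge k$, that $m=nd$, and that each input is read by at most $\Delta$ outputs.

Let $\chi(y)=(-1)^{f(g(y))}$. We will split the cube into a set $G$, where $g$ has few nonzero first and second derivatives, and its complement. Off $G$, a union bound over restrictions succeeds with room to spare. On $G$, the source looks locally like a sum of independent sparse vectors, so we only need to count sparse vectors.

### 3.1 Splitting the cube

For any function $h$ on $\mathbb F_2^m$, let $\mathrm{Inf}(h)=\sum_b\Pr[h(Y)\ne h(Y+e_b)]$. The edge-isoperimetric inequality says that a random point of a set of measure $\mu$ has, on average, at least $\log(1/\mu)$ neighbours outside the set. Applying it to the fibres of $h$ bounds the Shannon entropy:
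$$H(h(Y))\le\mathrm{Inf}(h).\tag{3}$$

Write $\partial_ag(y)=g(y)+g(y+e_a)$, and define
$$S_1(y)=\{\{a\}:\partial_ag(y)\ne0\},\qquad S_2(y)=\{\{a,b\}:\partial_a\partial_bg(y)\ne0\}.$$
Each member has a *witness*: an output at which its derivative is nonzero. Membership persists when we flip an input that the witness does not read.

Put $\Lambda_1=\lceil k^{1.1}\rceil$ and $\Lambda_2=\lceil k^{1.3}\rceil$. Let $s_1(y)=|S_1(y)|$. Let $s_2(y)$ be the largest number of edges in a subgraph of $S_2(y)$ of maximum degree at most $4\Lambda_1$.

**Lemma 7.** There are integers $\lambda_j\in[\Lambda_j,2\Lambda_j)$ such that $G=\{y:s_1(y)\le\lambda_1,\ s_2(y)\le\lambda_2\}$ satisfies $\mathrm{Inf}(1_G)\le8d$.

*Proof.* Let $\bar s=\min(s_j,2\Lambda_j)$. At $y$, choose $\bar s(y)$ members of a family attaining $s_j(y)$, together with witnesses. Each member is destroyed by at most $d$ of the single flips. Thus
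$$\sum_b(\bar s(y)-\bar s(y+e_b))_+\le2d\Lambda_j.$$
For uniformly random $\lambda_j$, the event $s_j(y)>\lambda_j\ge s_j(y+e_b)$ has probability at most $(\bar s(y)-\bar s(y+e_b))_+/\Lambda_j$. So the indicator of $s_j\le\lambda_j$ has expected influence at most $4d$. Choose each $\lambda_j$ to meet this bound. ∎

### 3.2 Outside $G$

Let $R=\lceil k^{1.05}\rceil$. Call a map $g'$ *rich* if there are disjoint input sets $I_1,\dots,I_r$ and, for each $j$, a family $\mathcal H_j$ of at least $2R$ subsets of $I_j$, each of size one or two, such that:

1. for every $J\in\mathcal H_j$, some output depends only on the inputs in $J$ and has degree $|J|$;
2. any subfamily containing at least half of $\mathcal H_j$ contains $k^{0.05}$ pairwise disjoint sets.

**Lemma 8.** With probability $1-o(1)$ over $f$, every rich map $g'$ of size at most $k^{r+0.02}$ satisfies $|\mathbb E(-1)^{f(g'(Y))}|\le\delta$.

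*Proof.* Fix $g'$. Let $x^{(j)}(y)\in\mathbb F_2^{\mathcal H_j}$ list the outputs given by condition 1. In a fixed monomial order, they have the distinct leading monomials $y^J=\prod_{a\in J}y_a$.

Let $W\subseteq\mathbb F_2^{\mathcal H_j}$ be a subspace of dimension less than $R$. The set $\{y:x^{(j)}(y)\in W\}$ is the zero set of a space of linear combinations of these outputs. That space has dimension greater than $|\mathcal H_j|/2$. By condition 2, its leading monomials include $k^{0.05}$ pairwise disjoint ones. Every function on the zero set is a combination of multilinear monomials divisible by none of these. Hence the zero set has measure at most $(3/4)^{k^{0.05}}$.

Now draw $R$ independent assignments to each $I_j$, and one assignment to the remaining inputs. Their combinations form a grid of $R^r$ points, each uniformly distributed. Call the grid *good* if, for each $j$, the $R$ resulting vectors $x^{(j)}$ are linearly independent. This fails with probability at most $rR(3/4)^{k^{0.05}}\le\delta/3$.

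The polynomial $f$ contains a uniformly random multilinear form in $x^{(1)},\dots,x^{(r)}$, independent of its other coefficients. So the values of $f\circ g'$ on a good grid are independent uniform bits. By Hoeffding's inequality, the grid average of $(-1)^{f\circ g'}$ exceeds $\delta/3$ in absolute value with probability at most $2e^{-\delta^2R^r/18}$.

If $|\mathbb E(-1)^{f(g'(Y))}|>\delta$, then at least a $\delta/3$ fraction of grids are good and have such an average. By Markov's inequality, this happens with probability at most $(6/\delta)e^{-\delta^2R^r/18}$ over $f$. Since $\delta^2R^r\ge k^{r+0.08}$, a union bound over $g'$ completes the proof. ∎

Averaging over sets on which a random polynomial takes independent values is also used in [GGHNY, AGMR].

**Lemma 9.** If $f$ satisfies the conclusion of Lemma 8, then $|\mathbb E[\chi(Y)1_{G^c}(Y)]|=O(\delta)$.

*Proof.* Put $p=k^{-0.02}$, so that $pd\le\delta$. Keep each input alive with probability $p$ and fix the rest according to $Y$. Call this restriction $\rho$. By (2), $g_\rho$ has size at most $k^{r+0.02}$ except with probability $O(\delta)$.

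Fix $Y=y\notin G$. There is a family $\mathcal H$ consisting either of $\Lambda_1$ singletons from $S_1(y)$, or of $\Lambda_2$ pairs from $S_2(y)$ with maximum degree at most $4\Lambda_1$. Each member meets at most $D$ members, where $D=1$ or $D=8\Lambda_1$ respectively. Fix a witness for each member.

Assign each live input at random to one of $I_1,\dots,I_r$. The number of members inside $I_j$ has mean $\mu$ equal to $\Lambda_1p/r$ or $\Lambda_2(p/r)^2$, and variance at most $D\mu$. In both cases
$$\mu=\Omega(k^{1.08}),\qquad\mu/D=\Omega(k^{0.16}).$$
Discard the members whose witness reads a further live input. In expectation, at most $pd\mu\le\delta\mu$ are discarded. By Chebyshev's and Markov's inequalities, except with probability $O(\delta)$, each $I_j$ retains a family $\mathcal H_j$ of at least $\mu/2\ge2R$ members.

The witnesses give condition 1. Greedy selection finds $\mu/(4D)$ disjoint sets in any half of $\mathcal H_j$, which gives condition 2. So $g_\rho$ is rich.

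Let $Y'$ be a fresh completion of $\rho$. Lemma 8 now gives $|\mathbb E[\chi(Y')1_{G^c}(Y)]|=O(\delta)$. Changing one coordinate at a time shows that $\Pr[1_G(Y)\ne1_G(Y')]\le p\,\mathrm{Inf}(1_G)\le8\delta$. The lemma follows because $Y'$ is uniform. ∎

### 3.3 The top-degree form on sparse vectors

Let $T(x_1,\dots,x_r)$ be the $r$-th derivative of $f$ in directions $x_1,\dots,x_r$. It does not depend on the base point, and it is a uniformly random alternating $r$-linear form. In particular, its values on the $r$-subsets of a linearly independent set are independent uniform bits, and they determine $T$ on the span of that set.

For a subspace $V$, put
$$\beta(V)=\mathbb E_{x_1,\dots,x_r\in V}(-1)^{T(x_1,\dots,x_r)}.$$
Averaging over one argument gives the indicator that a linear form vanishes. So $\beta\ge0$, and restricting any argument to a smaller subspace can only increase the average (as in [Lov]). Also, $r$ applications of Cauchy–Schwarz give, for every $x_0$,
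$$\big|\mathbb E_{x\in V}(-1)^{f(x_0+x)}\big|\le\beta(V)^{1/2^r}.\tag{4}$$

Put $\kappa=\lfloor k/2\rfloor$, $v=2\lceil\log k\rceil$ and $u=rv$.

**Lemma 10.** For large $C_0$, the following holds with probability $1-o(1)$. For every linearly independent set $B$ of $\kappa$ vectors of weight at most $\Delta$, at least half of the $u$-subsets $U\subseteq B$ satisfy $\beta(\operatorname{span}U)\le\delta$.

*Proof.* Let $q_j$ be the probability that a uniformly random $j$-linear form $T'$ on $(\mathbb F_2^v)^j$ has bias $\mathbb E(-1)^{T'}>j2^{-v/2}$. For $j=2$, this forces a random matrix to have rank below $v/2$. So $q_2=O(2^{-v^2/4})$.

For $j\ge3$, it forces more than $2^{v/2}$ of the slices $T'(x,\cdot)$ to have bias above $(j-1)2^{-v/2}$. Among the corresponding $x$ are $v/2$ linearly independent vectors. Slices at independent vectors are independent, so $q_j\le2^{v^2/2}q_{j-1}^{v/2}$. Thus $q_r=2^{-\Omega(v^r)}$.

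Split a $u$-set $U$ into $r$ blocks of size $v$, and restrict the $j$-th argument of $T$ to the span of block $j$. Since $r2^{-v/2}\le\delta$, monotonicity shows that at most $2^{(1-c)\binom ur}$ alternating forms on $\operatorname{span}U$ have $\beta>\delta$. Here $c>0$ depends only on $r$.

Fix $B$, and let $\mathcal F$ be the set of alternating forms on its span that violate the lemma. If $\mathcal F$ is nonempty, draw $T^*$ uniformly from it. Conditioning on whether $\beta(\operatorname{span}U)>\delta$ for $T^*$ gives
$$\mathbb E_U\,H(T^*|_U)\le1+(1-c/2)\tbinom ur\le(1-c/4)\tbinom ur.$$
By Shearer's inequality, $\log|\mathcal F|\le(1-c/4)\binom\kappa r$. So $B$ violates the lemma with probability at most $2^{-(c/4)\binom\kappa r}$.

There are at most $(n+1)^{\Delta\kappa}\le(n+1)^{nd/2}$ sets $B$. Since $k^r\ge C_0^r\,dn\log n$, a union bound applies. ∎

Call a distribution on vectors of weight at most $\Delta$ *spread* if it has mass at least $k/(4m)$ outside every subspace of dimension at most $k/2$. Put $\tau=\lceil mk^{-0.99}\rceil$.

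**Lemma 11.** Suppose $f$ satisfies the conclusion of Lemma 10. If $V$ is spanned by $\tau$ independent samples from a spread distribution, then $\mathbb E\,\beta(V)=O(\delta)$.

*Proof.* The expected number of samples needed to reach rank $\kappa$ is at most $2m$. So with probability at least $1/2$, a list of $4m$ samples contains an independent set $B$ of size $\kappa$. In that case, mark $\kappa$ entries forming such a set.

Permute the list at random; it is still an i.i.d. sequence. The expected position of the $u$-th marked entry is at most $4um/\kappa$. So with conditional probability at least $1/2$, it lies among the first $\tau_0=\lceil8um/\kappa\rceil$ entries. Independently of the positions, the first $u$ marked entries form a uniform $u$-subset of $B$.

By Lemma 10 and monotonicity, $\tau_0$ samples therefore span a space with $\beta\le\delta$ with probability at least $1/8$. The $\tau$ samples contain $\lfloor\tau/\tau_0\rfloor=k^{\Omega(1)}$ independent batches of this size. Hence $\mathbb E\,\beta(V)\le\delta+(7/8)^{k^{\Omega(1)}}$. ∎

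### 3.4 Inside $G$

**Lemma 12.** If $f$ satisfies the conclusion of Lemma 10, then $|\mathbb E[\chi(Y)1_G(Y)]|=O(\delta^{1/2^r})$.

*Proof.* Let $\xi_a(y)=\partial_ag(y)$ if both $y$ and $y+e_a$ lie in $G$, and let $\xi_a(y)=0$ otherwise. This vector has weight at most $\Delta$, and $\xi_a(y+e_a)=\xi_a(y)$.

**Step 1: the $\xi_a$ are stable.** We claim that
$$\Lambda:=\sum_a\mathrm{Inf}(\xi_a)=O(k^{1.3}).$$
Up to a factor of two, it suffices to count pairs $(a,b)$ with $0\ne\xi_a(y)\ne\xi_a(y+e_b)$, on average over $y$. For these pairs, $y$ and $y+e_a$ lie in $G$.

The pairs with $y+e_b\notin G$ contribute at most $2\Lambda_1\cdot8d$. Substituting $y+e_a$ for $y$ gives the same bound for the pairs with $y+e_a+e_b\notin G$.

For the remaining pairs, all four points lie in $G$ and $\{a,b\}\in S_2(y)$. In the graph they form, a vertex $a$ has degree at most $s_1(y)+s_1(y+e_a)\le4\Lambda_1$. So this graph has at most $s_2(y)\le2\Lambda_2$ edges. This proves the claim.

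**Step 2: linearization.** Let $a_1,a_2,\dots$ be independent uniform elements of $[m]$. Let $z_1,\dots,z_\tau$ be uniform bits, and put $Y^i=Y+\sum_{l\le i}z_le_{a_l}$. Each $Y^i$ is uniform and independent of the $a$'s. By a union bound over single steps, except with probability
$$8d\tau/m+\tau^2\Lambda/m^2=O(k^{-0.6}),$$
the function $1_G$ is constant along $Y^0,\dots,Y^\tau$, and $\xi_{a_i}(Y^{i-1})=\xi_{a_i}(Y)$ for every $i\le\tau$. In that case, if $Y\in G$, then
$$g(Y^\tau)=g(Y)+\sum_{i\le\tau}z_i\,\xi_{a_i}(Y).$$
Put $V=\operatorname{span}\{\xi_{a_i}(Y):i\le\tau\}$. By (4) and Jensen's inequality,
$$|\mathbb E[\chi(Y)1_G(Y)]|\le\big(\mathbb E[1_G(Y)\beta(V)]\big)^{1/2^r}+O(k^{-0.6}).\tag{5}$$

**Step 3: making the samples independent.** We use the conditioning argument known as pinning, or correlation rounding [RT]. Put
$$\eta_i=(a_i,\xi_{a_i}(Y)),\qquad\Pi_j=(1_G(Y),\eta_1,\dots,\eta_j),\qquad h_j=H(\eta_{j+1}\mid\Pi_j).$$
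By exchangeability, $h_j$ is nonincreasing. By (3), $\log m\le h_j\le\log m+\Lambda/m$. So with $L=\lceil k^{0.4}\rceil$, some $j\le L\tau$ satisfies $h_j-h_{j+\tau}\le\Lambda/(mL)$. Fix this $j$.

Given $\Pi_j$, the variables $\eta_{j+1},\dots,\eta_{j+\tau}$ have a common marginal. The expected relative entropy of their joint law from the product of their marginals is
$$\sum_{i=0}^{\tau-1}(h_j-h_{j+i})\le\frac{\tau\Lambda}{mL}=O(k^{-0.09}).$$
By Pinsker's inequality, the expected statistical distance is $O(\delta)$. We may use these $\tau$ samples to define $V$ in (5), since this does not change the joint law of $(Y,V)$.

**Step 4: the marginal is spread.** Once $a_1,\dots,a_j$ are fixed, $\Pi_j$ partitions the cube into cells. Given $\Pi_j$, the point $Y$ is uniform on its cell $A$. Let $b(A)$ be the average number of neighbours outside $A$ of a point of $A$. Then
$$\mathbb E\,b(A)\le8d+j\Lambda/m=O(k^{0.71}).$$
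So $b(A)\le k/4$ except with probability $O(\delta)$.

Take such a cell $A\subseteq G$, and any subspace $W$ of dimension at most $k/2$. Split $A$ according to the coset $g(y)+W$. Since $H_\infty(X)\ge k$, every part has measure at most $2^{-k/2}$.

By edge isoperimetry, a random $y\in A$ has on average at least $k/2$ neighbours outside its part. On average, at least $k/4$ of these neighbours $y+e_a$ lie in $A$, and for them $\xi_a(y)\notin W$. So the conditional law of $\xi_{a_{j+1}}(Y)$ is spread.

Steps 3 and 4 and Lemma 11 give $\mathbb E[1_G(Y)\beta(V)]=O(\delta)$. Now apply (5). ∎

The conclusions of Lemmas 8 and 10 do not depend on the source. When both hold, Lemmas 9 and 12 give $|\mathbb E\chi(Y)|=O(\delta^{1/2^r})=n^{-\Omega(1)}$ for every source considered. This proves Theorem 1. ∎

## 4. Proof of Proposition 3

Assume $f(0)=0$. Orthogonality refers to the bilinear form $B(x,x')=f(x+x')+f(x)+f(x')$. Put $t=\lfloor n^{1/4}/2\rfloor$.

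Greedily choose pairwise orthogonal vectors $w_{ab}$, for $1\le a\le b\le t$, with $f(w_{ab})=1$ and with disjoint supports of size at most $4t^2$. These use at most $n/4$ coordinates.

Suppose the process gets stuck. Split the unused coordinates into blocks of size $2t^2$. Each block supports a $t^2$-dimensional subspace orthogonal to the chosen vectors. Since the process is stuck, $f$ vanishes on the sum of any two of these subspaces. Being quadratic, it vanishes on the sum of all of them. This gives a $t^2$-local source of min-entropy $\Omega(n)$, which suffices.

Otherwise, take $t$ disjoint unused blocks of size $\lfloor d/2\rfloor+t^2$. Let $X_1,\dots,X_t$ be independent, with $X_a$ uniform on a $\lfloor d/2\rfloor$-dimensional subspace that is supported on block $a$ and orthogonal to all the chosen vectors. Put
$$X=\sum_aX_a+\sum_af(X_a)\,w_{aa}+\sum_{a<b}B(X_a,X_b)\,w_{ab}.$$
This source is $d$-local and has min-entropy $t\lfloor d/2\rfloor$. In the expansion of $f(X)$, each term $f(X_a)$ and $B(X_a,X_b)$ occurs twice. So $f(X)=0$. ∎

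## 5. Proof of Theorem 4

Let $X=P(Y)$, where $Y$ is uniform on $E=\mathbb F_2^m$ and $P$ has degree at most $d$. Following [CZ, Li16], we compute polynomially many bits, most of which are almost $t$-wise independent, and then apply a resilient function. The new step is to produce independent sources from $X$.

### 5.1 Cited tools

We use four polynomial-time constructions. We say that $A$ is *$\varepsilon$-uniform given $B$* if $(A,B)$ is within $\varepsilon$ of $(U,B)$, where $U$ is uniform and independent of $B$.

**(E1)** [Li15]. For $\log^{12}n\le\ell\le n$, there is a function $\mathrm{IExt}$ from three $n$-bit strings to $0.9\ell$ bits with the following property. Suppose that $W$ is independent of $(X^1,X^2)$, and that $W$, $X^1$ and every $(X^2\mid X^1=x)$ have min-entropy at least $\ell$. Then $\mathrm{IExt}(W,X^1,X^2)$ is $2^{-\ell^{\Omega(1)}}$-uniform given $(X^1,X^2)$.

**(E2)** [GUV]. If $\ell$ is at least a large constant times $\log(1/\varepsilon)$, there is a function $\mathrm{SExt}$ with seed length $O(\log(n/\varepsilon))$ and $\ell/2$ output bits with the following property. On an $n$-bit source of min-entropy at least $\ell$ and an independent uniform seed, its output is $\varepsilon$-uniform given the seed.

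**(E3)** [CGL, Theorem 1, in its form for tampering without fixed points]. There is $\gamma\in(0,1)$ such that, for $t\le\nu^\gamma$, there is a one-bit function $\mathrm{nm}$ of two $\nu$-bit strings with the following property. Suppose that $(B,B_1,\dots,B_t)$ is independent of $(B',B_1',\dots,B_t')$, that $B$ and $B'$ have min-entropy at least $\nu-\nu^\gamma$, and that $B_j\ne B$ and $B_j'\ne B'$ always. Then $\mathrm{nm}(B,B')$ is $2^{-\nu^{\Omega(1)}}$-uniform given all the $\mathrm{nm}(B_j,B_j')$. (Randomized tampering reduces to deterministic tampering by fixing its coins.)

**(E4)** [Li16], building on [CZ]. For $t\ge c\log^{21}N$, there is an $N^{-\Omega(1)}$-extractor $\mathrm{BFExt}$, with $t^{\Omega(1)}$ output bits, for the following $N$-bit sources. Outside some set of at most $N^{0.8}$ coordinates, every $t$ coordinates are jointly within $N^{-t-1}$ of uniform.

We also use the chain rule. If $B$ takes at most $2^b$ values, then except with probability $2^{-a}$ over $B$, conditioning on $B$ lowers the min-entropy of a random variable by at most $b+a$.

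### 5.2 Three algebraic lemmas

Identify $x\in\mathbb F_2^n$ with a polynomial $x(z)\in\mathbb F_2[z]$ of degree below $n$. For $\alpha$ in a field $\mathbb K$ of characteristic two, define the $\mathbb F_2$-linear map
$$L_{\alpha,w}(x)=\big(x(\alpha),x(\alpha^2),\dots,x(\alpha^w)\big).$$

**Lemma 13** (Gabizon–Raz [GR]). On any subspace of dimension at most $w$, the map $L_{\alpha,w}$ is injective for all but at most $nw^2$ elements $\alpha\in\mathbb K$.

*Proof.* Take a basis $x_1,\dots,x_{w'}$ with degrees $e_1<\dots<e_{w'}$. In $\det(x_i(z^j))_{i,j\le w'}$, the term of a permutation $\pi$ has degree $\sum_ie_i\pi(i)$. Only the identity maximizes this. So the determinant is a nonzero polynomial of degree at most $nw^2$, and $L_{\alpha,w}$ is injective away from its roots. ∎

The next lemma shows that these maps condense polynomial sources with no error at all, for all but polynomially many $\alpha$.

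**Lemma 14.** Let $a$ be a positive integer with $H_\infty(X)\ge2a+7$, and let $w=(a+4)^d$. Then $H_\infty(L_{\alpha,w}(X))\ge a$ for all but at most $2nw^2$ elements $\alpha$.

*Proof.* Let $A:\mathbb F_2^{a+3}\to E$ be a uniformly random affine map. Its values are uniform and pairwise independent. So $P\circ A$ is injective with probability at least $3/4$. Since $P\circ A$ has degree at most $d$, its image spans a space $W_A$ of dimension at most $w$.

If $\alpha$ violates the conclusion, some fibre of $L_{\alpha,w}\circ P$ has measure above $2^{-a}$. The number of points that $A$ sends into this fibre has mean $\mu>8$ and variance at most $\mu$. By Chebyshev's inequality, it is at least two with probability at least $3/4$.

So for each violating $\alpha$, the map $L_{\alpha,w}$ fails to be injective on $W_A$ with probability at least $1/2$. For each $A$, at most $nw^2$ elements $\alpha$ fail, by Lemma 13. Averaging over $A$ proves the claim. ∎

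The third lemma is a randomized relative of the subspace partitions of Cohen and Tal [CT]. Its use below resembles the quadratic conditioning of [CGZ].

**Lemma 15.** Let $E'$ be a finite $\mathbb F_2$-vector space, and let $Q':E'\to\mathbb F_2^{K'}$ have degree at most $d$. There is a random affine map $A:\mathbb F_2^\ell\to E'$ such that:

1. $Q'\circ A$ is constant;
2. $A(v)$ is uniform for each fixed $v$;
3. every event has probability at most $2^{\ell dK'(\ell+1)^d}$ times its probability under a uniformly random affine map.

*Proof.* Draw $y$ uniformly, and let $F_0$ be its fibre under $Q'$. For $j=1,\dots,\ell$, draw $h_j$ uniformly from $y+F_{j-1}$, and put $F_j=F_{j-1}\cap(F_{j-1}+h_j)$. Define $A(v)=y+\sum_jv_jh_j$.

By induction, $F_j$ is the set of $z$ such that $Q'$ equals $Q'(y)$ on all of $z+\operatorname{span}(h_1,\dots,h_j)$. Also, given $Q'(y),h_1,\dots,h_j$, the point $y$ is uniform on $F_j$. Indeed, given the earlier data, $y$ and $y+h_j$ are independent uniform points of $F_{j-1}$, and we then condition on their sum. Since $F_\ell$ is invariant under translation by each $h_j$, claims 1 and 2 follow.

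A degree-$d$ polynomial on $\mathbb F_2^j$ is determined by its values at the at most $(\ell+1)^d$ points of weight at most $d$. So the indicator of $F_j$ is a nonzero polynomial of degree at most $dK'(\ell+1)^d$. By the Reed–Muller distance bound, $F_j$ has density at least $2^{-dK'(\ell+1)^d}$. Multiplying over the $\ell$ draws gives claim 3. ∎

### 5.3 The construction

Let $N$ be the least power of two with $N\ge n^4$. Let $t\ge\log^{22}n$ be an integer, fixed below, and put $\varepsilon=N^{-t-2}$. Let $s=O(t^2)$ be the seed length in (E2).

Put $\nu=t^{C_1}$ and $\ell=t^{C_2}$. Choose the absolute constants $C_2\gg C_1\gg1$ so that the errors in (E1)–(E3) are at most $\varepsilon$, and
$$\nu^\gamma\ge ts+\log(N/\varepsilon),\qquad\ell\ge2\nu,\qquad2n^32^{-\ell}\le\varepsilon^2.$$

For $i\in\mathbb F_N$, write $M_i^a=L_{i,(a+4)^d}$. Below, $|\cdot|$ is length in bits, and strings are padded with zeros to length $n$ where needed. On input $x$, compute the following for each *row* $i\in\mathbb F_N$.

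1. Let $S_i=M_i^\ell(x)$, viewed as an element of the field $\mathbb K$ of size $2^{|S_i|}$.
2. Let $W_i=L_{S_i,w^*}(x)$, where $w^*=(\ell+1)^{2d}$. Put $b_0=t|W_i|(\ell+1)^d$.
3. For $q=1,2,3$, let $X_i^q=M_i^{b_{q-1}+2\ell}(x)$, and put $b_q=b_{q-1}+t|X_i^q|$.
4. Let $R_i$ be the first $\nu-\log N$ bits of $\mathrm{IExt}(W_i,X_i^1,X_i^2)$, and let $R_i^0$ be the first $s$ bits of $R_i$.
5. Let $R_i'$ be the first $\nu-\log N$ bits of $\mathrm{SExt}(X_i^3,R_i^0)$.
6. Let $Z_i=\mathrm{nm}\big((R_i,i),(R_i',i)\big)$.

The output is $\mathrm{BFExt}((Z_i)_{i\in\mathbb F_N})$. A composition similar to steps 5 and 6 appears in [ACO].

We have $b_0=\ell^{O(d)}$ and $|X_i^q|=\ell^{O(d^{q+1})}$. Put
$$K=t\big(|S_i|+|X_i^1|+|X_i^2|+|X_i^3|\big),\qquad k^*=3\ell+\ell dK(\ell+1)^{2d}.$$
Then $k^*\le t^{C_3d^4}$ for an absolute constant $C_3$. Take $t=\lfloor k^{1/(C_3d^4)}\rfloor$, so that $k\ge k^*$. With $C=23C_3$, the hypothesis of the theorem gives $t\ge\log^{22}n$.

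All strings in a row have length at most $k^*\le n$, and fields of characteristic two can be constructed deterministically in polynomial time. So the running time is $\mathrm{poly}(n)$.

### 5.4 Analysis

Call row $i$ *good* if $H_\infty(S_i)\ge\ell$ and $H_\infty(X_i^q)\ge b_{q-1}+2\ell$ for $q=1,2,3$. By Lemma 14, at most $8n^3\le N^{0.8}$ rows are not good.

Fix a good row $i$ and a set $J\ni i$ of at most $t$ rows. A subscript $J$ denotes the tuple over these rows.

**Lemma 16.** The source can be generated together with a uniform $V\in\mathbb F_2^\ell$ and a random function $\Phi$ on $\mathbb F_2^\ell$ so that:

- (a) $V$ is independent of $(\Phi,X_J^1,X_J^2,X_J^3)$, and $W_J=\Phi(V)$;
- (b) $\Phi$ ranges over at most $2^{b_0}$ functions;
- (c) except with probability $2\varepsilon$, the component $\Phi_i$ is injective.

*Proof.* Let $Q(y)$ be the tuple $(S_J,X_J^1,X_J^2,X_J^3)$ computed from $x=P(y)$. It is linear in $x$, so it has degree at most $d$ in $y$. It has at most $K$ bits.

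Let $E'$ be the space of affine maps $B:\mathbb F_2^\ell\to E$. Let $Q'(B)$ list the values $Q(B(u))$ for $u$ of weight at most $d$. Then $Q'$ has degree at most $d$, has at most $K(\ell+1)^d$ bits, and determines $Q\circ B$.

Apply Lemma 15 to $Q'$, and write $A(u,v)=A(v)(u)$. Then $Q(A(u,v))$ does not depend on $v$. Also, for each $v$, the map $A(\cdot,v)$ is a uniformly random affine map.

Draw $U,V\in\mathbb F_2^\ell$ uniformly and independently of each other and of $A$. The point $Y=A(U,V)$ is uniform, so we may use it to generate $X$. Let $\Phi(v)$ be the tuple $W_J$ computed from $P(A(U,v))$. Both $\Phi$ and $Q(Y)$ are functions of $(A,U)$, which proves (a).

The seeds $S_J$ do not vary with $v$. So $\Phi$ is a polynomial map of degree at most $d$ in $\ell$ variables, with at most $t|W_i|$ output bits. Counting coefficients proves (b).

For (c), first suppose that $A$ were uniformly random. For $v\ne v'$, the points $A(U,v)$ and $A(U,v')$ would then be independent and uniform, and would collide under $P$ with probability at most $2^{-k}$. By claim 3 of Lemma 15, the map $v\mapsto P(A(U,v))$ therefore fails to be injective with probability at most
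$$2^{2\ell+\ell dK(\ell+1)^{2d}-k}\le2^{-\ell}\le\varepsilon.$$

Next, $P(A(u,v))$ has degree at most $d$ in each of $u$ and $v$. So its image spans a space of dimension at most $w^*$. By Lemma 13, $L_{\alpha,w^*}$ is injective on this space for all $\alpha$ outside a set $\mathrm{Bad}(A)\subseteq\mathbb K$ of size at most $n^3$. This set does not depend on $U$.

The seed $S_i$ is a function of $A(U,0)$, and the points $A(u,0)$ are uniform and pairwise independent. Since row $i$ is good,
$$\mathbb E_A\,\mathrm{cp}(S_i\mid A)\le2^{-\ell}+2^{-\ell}.$$
By Cauchy–Schwarz, $\Pr[S_i\in\mathrm{Bad}(A)]\le(2n^32^{-\ell})^{1/2}\le\varepsilon$. Outside these two failure events, $\Phi_i$ is a composition of injective maps. ∎

**Lemma 17.** The bit $Z_i$ is $O(\varepsilon)$-uniform given $Z_{J\setminus\{i\}}$.

*Proof.* We condition in three stages. All errors are averaged over the values conditioned on.

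*Stage 1.* Condition on $\Phi$. By Lemma 16, $W_i$ is now independent of $(X_i^1,X_i^2)$, and it has min-entropy $\ell$ except with probability $2\varepsilon$. By the chain rule, except with probability $2\cdot2^{-\ell}$, the block $X_i^1$ has min-entropy at least $\ell$ given $\Phi$, and $X_i^2$ has min-entropy at least $\ell$ given $(\Phi,X_i^1)$. So by (E1), $R_i$ is $O(\varepsilon)$-uniform given $(\Phi,X_i^1,X_i^2)$.

*Stage 2.* Condition on $\Gamma=(\Phi,X_J^1,X_J^2)$, which takes at most $2^{b_2}$ values. Since $V$ is independent of $\Gamma$, the conditional law of $R_i$ depends only on $(\Phi,X_i^1,X_i^2)$. So $R_i$ is still $O(\varepsilon)$-uniform. All of $R_J$ is now a function of $V$, and hence independent of $X_J^3$. By the chain rule, $X_i^3$ has min-entropy at least $\ell$ except with probability $2^{-\ell}$.

*Stage 3.* Condition also on $R_J^0$, which is a function of $V$ with at most $2^{ts}$ values. Now $R_J'$ is a function of $X_J^3$, so it is independent of $R_J$. The conditional law of $R_i'$ depends only on $(\Gamma,R_i^0)$, so it is $O(\varepsilon)$-uniform by (E2).

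Given $\Gamma$, couple $R_i$ to a uniform string and apply the chain rule to that string. This shows that, after conditioning on $R_J^0$, the string $R_i$ is within $O(\varepsilon)$ of having min-entropy at least
$$\nu-\log N-ts-\log(1/\varepsilon)\ge\nu-\nu^\gamma.$$
The appended row indices ensure that $(R_j,j)\ne(R_i,i)$ and $(R_j',j)\ne(R_i',i)$ for $j\ne i$. So (E3) applies, up to a total error of $O(\varepsilon)$. ∎

Apply Lemma 17 one row at a time. Any $t$ good bits $Z_i$ are then jointly within $O(t\varepsilon)\le N^{-t-1}$ of uniform. By (E4), the output consists of $t^{\Omega(1)}=k^{\Omega(1/d^4)}$ bits that are within $n^{-\Omega(1)}$ of uniform. This proves Theorem 4. ∎

### 5.5 Proof of Corollary 5

Use Theorem 4 with degree $j=\lceil(\log n/\log\log n)^{1/5}\rceil$ and min-entropy $k_0=(\log n)^{Cj^4}=n^{o(1)}$.

(a) Apply a $p$-random restriction with $p=n^{-2/j}/d$. Some output keeps $j$ or more live inputs with probability at most $n(pd)^j=1/n$. If $H_\infty(X)\ge8dn^{2/j}k_0$, then by Lemma 6 the restricted source has min-entropy at least $k_0$ except with probability $1/n$. So $X$ is within $2/n$ of a mixture of degree-$j$ sources of min-entropy at least $k_0$. The threshold $8dn^{2/j}k_0$ has the stated form.

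(b) Let the circuit have depth $D$. Apply $D$ successive restrictions with parameter $p_0=n^{-\alpha/(2D)}$. By the switching lemma [Hås], a width-$h$ CNF or DNF fails to become a decision tree of depth at most $h$ with probability $O(p_0h)^h$. Take $h$ to be a large constant and take a union bound over the gates, layer by layer. Except with probability $1/n$, every output then has degree at most $h\le j$. By Lemma 6, min-entropy $n^{\alpha/2}/8\ge k_0$ remains except with probability $1/n$. Conclude as in (a). ∎
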